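# Integer matrices with a given characteristic polynomial: the sharp uniform bound and van der Waerden's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of $n\times n$ integer matrices with entries in $[-T,T]$ and characteristic polynomial $f$ is $O_n(T^{n(n-1)/2}(\log T)^{n-1})$, uniformly in $f$. This is best possible and proves a conjecture of Habegger, Ostafe and Shparlinski. We then prove the conjectures of Rivin and of Anderson and O'Dorney on matrices whose characteristic polynomial is reducible or has Galois group other than $S_n$. We also determine the density of matrices with squarefree discriminant.

## 1. Introduction

Fix $n\ge2$, let $T\ge 2$, and put $\nu=n(n-1)/2$. For a matrix $A$, let $|A|$ be the largest absolute value of an entry and let $\chi_A$ be the characteristic polynomial. Implied constants depend only on $n$, and on $\varepsilon>0$ where it appears. For monic $f\in\mathbb Z[x]$ of degree $n$, put
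$$N_f(T)=\#\{A\in \mathrm{Mat}_n(\mathbb Z): |A|\le T,\ \chi_A=f\}.$$

### Previous results

For *fixed* irreducible $f$, Eskin, Mozes and Shah [EMS] showed that $N_f(T)$ has order $T^\nu$. For fixed $f$ with distinct integer roots, Shapira and Zheng [SZ] found the order $T^\nu(\log T)^{n-1}$. Luo, Song and Zeng [LSZ] recently obtained $N_f(T)\sim c_fT^\nu(\log T)^{\ell-1}$ for every fixed $f$, where $\ell$ counts irreducible factors with multiplicity. These results are not uniform in $f$.

Habegger, Ostafe and Shparlinski [HOS, Conjecture 1.1] conjectured that $N_f(T)\le T^{\nu+o(1)}$ uniformly in $f$. They proved this for $n=2$, and obtained the exponent $n^2-n-1+o(1)$ for $n\geq 4$. Browning, Gundlach and Sawin [BGS] have since obtained a new uniform bound by Fourier analysis. (I have seen only excerpts of [BGS], so I do not quote its exponents.) Habegger [H] settled $n=3$ with the bound $O(T^3(\log T)^6)$. To my knowledge the conjecture was open for every $n\ge4$.

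Among the integer matrices with $|A|\le T$, let

- $E_n(T)$ count those with an integer eigenvalue;
- $R_n(T)$ count those with $\chi_A$ reducible;
- $M_n(T)$ count those for which $\chi_A$ does not have Galois group $S_n$.

Thus $E_n\le R_n\le M_n$. Katznelson's count of singular matrices gives
$$E_n(T)\asymp T^{n^2-n+1}\log T;\tag{1}$$
see [AO, Theorem 2.1]. Rivin conjectured that $R_n(T)$ has the same order (see [AO, §1]). Anderson and O'Dorney [AO, Conjecture 1.2] conjectured this for $M_n(T)$, as the matrix analogue of van der Waerden's conjecture, which was proved by Bhargava [B]. They showed that $M_n(T)\ll T^{n^2-1/2}\log T$. The problem is also studied in [BGS].

### New results

**Theorem 1.** *Uniformly over monic $f\in\mathbb Z[x]$ of degree $n$,*
$$N_f(T)\ll T^{n(n-1)/2}(\log T)^{n-1}.$$

By [SZ] or [LSZ], both exponents are optimal. For $n=3$ the theorem improves $(\log T)^6$ to $(\log T)^2$.

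**Theorem 2.** *We have*
$$M_n(T)-E_n(T)\ll\begin{cases}T^{n^2-n+1/2+\varepsilon},&n\ne4,\\ T^{13},&n=4.\end{cases}$$
*Consequently $M_n(T)\sim R_n(T)\sim E_n(T)\asymp T^{n^2-n+1}\log T$ for every $n\ge2$.*

**Theorem 3.** *Let $\beta(m)$ be the proportion of matrices $A$ modulo $m^2$ with $m^2\mid\operatorname{disc}\chi_A$. The number of integer matrices with $|A|\le T$ and $\operatorname{disc}\chi_A$ squarefree is*
$$(2T)^{n^2}\prod_p(1-\beta(p))+O(T^{n^2-1/5+\varepsilon}),$$
*and the product is positive.*

### Method and credits

The plan comes from the work of Ostafe and Shparlinski [OS] on squarefree determinants. They use the linearity of the determinant in one row or column for local estimates. They then use a bound for the fibres of the determinant, uniform in the value, to pass from sparse sets of values to sparse sets of matrices.

We carry out this plan for the whole characteristic polynomial, which is affine in each row (as used in [HOS]). In Hessenberg form, this linearity lets us solve for the first row. In place of exponential sums, we average over nearby lattices and unfold, in the tradition of Siegel and of Duke, Rudnick and Sarnak. For fixed $f$, [LSZ] unfolds along invariant flags. We use the flags generated by $v,Av,A^2v,\dots$, and this requires no equidistribution theorem.

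Lemma 7 is a variant of the Latimer–MacDuffee correspondence, and the count in Lemma 4 is in the style of Cohen and Lenstra. Section 5 combines Bhargava's ramification and double discriminant arguments [B], Dietmann's resolvent method (see [CD]), and Schmidt's idea of counting fields by small generators.

## 2. Ideals of $\mathbb Z[x]/(f)$

In this section $f\in\mathbb Z[x]$ is any monic polynomial of degree $d$, where $1\le d\le n$. Let $a_f(m)$ be the number of ideals of index $m$ in $\mathbb Z[x]/(f)$. It is multiplicative in $m$ and depends only on $f \bmod m$. Put
$$Z_p(f)=\sum_{k\ge0}\frac{a_f(p^k)}{p^k},\qquad P_f(X)=\prod_{p\le X}Z_p(f).$$
The ideals of index $p^k$ with additively cyclic quotient are the ideals $(p^k,x-a)$ with $f(a)\equiv0\pmod{p^k}$. Let $a_f^*(p^k)$ count the remaining ideals of index $p^k$.

**Lemma 4.** *Uniformly in $f$ and $p$,*
$$\sum_k \frac{k\,a_f^*(p^k)}{p^k}\ll \frac1{p^2},\qquad Z_p(f)\le1+\frac dp+O\Big(\frac1{p^{2}}\Big),\qquad \sum_k\frac{k\,a_f(p^k)}{p^k}\ll\frac1p .$$

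*Proof.* Let $a$ be Haar-random in $\mathbb Z_p$. For $\alpha\in\overline{\mathbb Q}_p$ and $s>0$, the condition $v_p(a-\alpha)\ge s$ confines $a$ to one class modulo $p^{\lceil s\rceil}$. Factoring a monic $g\in\mathbb Z_p[x]$ of degree $d$ into linear factors, we obtain
$$\mathbb P\big(v_p(g(a))\ge e\big)\le d\,p^{-\lceil e/d\rceil},\qquad \mathbb E\,v_p(g(a))\le \frac d{p-1}.\tag{2}$$
So the cyclic quotients contribute $1+\mathbb E\,v_p(f(a))\le1+d/(p-1)$ to $Z_p(f)$, and $O(1/p)$ to the third sum. It remains to prove the first estimate.

Let $G=\bigoplus_{i=1}^r\mathbb Z/p^{e_i}$, with $2\le r\le d$ and $e=e_1\ge\dots\ge e_r\ge1$. Take an ideal together with a group isomorphism from its quotient to $G$. Multiplication by $x$ and the image of $1$ give a pair $(X,v)\in\operatorname{End}(G)\times G$ with $f(X)=0$. This pair determines the ideal and the isomorphism. Hence the number of ideals with quotient isomorphic to $G$, divided by $|G|$, is at most
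$$\frac{|\operatorname{End}G|}{|\operatorname{Aut}G|}\,\mathbb P(f(X)=0),$$
where $X$ is uniform in $\operatorname{End}G$.

The induced matrix $\bar X$ on $G/pG$ is uniform among block triangular matrices, with blocks given by equal $e_i$. Since $X$ is invertible exactly when $\bar X$ is, the ratio above is at most $2^r$. We bound the probability in two ways.

First, if $f(X)=0$, then every irreducible factor of $\chi_{\bar X}$ divides $f\bmod p$. This leaves $O(1)$ choices for $\chi_{\bar X}$. Given the other entries, $\chi_{\bar X}$ determines $\bar X_{11}+\bar X_{22}$ and $\bar X_{11}\bar X_{22}$. So the probability is $O(p^{-2})$.

Second, $X+aI$ has the same distribution as $X$. The $(1,1)$ entry of $f(X+aI)$ is a monic polynomial of degree $d$ in $a$ over $\mathbb Z/p^e$. By (2), the probability is $O(p^{-e/d})$.

There are $O(e^{d-1})$ groups $G$ with given $e$, each of order at most $p^{de}$. The first sum is therefore
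$$\ll\sum_{e\ge1}e^d\min(p^{-2},p^{-e/d})\ll p^{-2}.\qquad\square$$

By Mertens' theorem, for $X\ge2$ and $c\geq1$,
$$P_f(X)\ll(\log X)^d,\qquad P_f(X^c)\ll_c P_f(X).\tag{3}$$

The next lemma is needed only for Theorem 2 with $n=4$.

**Lemma 5.** *If $W\ge T$, then $\sum_{w\in\mathbb Z,\,|w|\le W}P_{f+w}(T)\ll W\log T$.*

*Proof.* We may assume that $T$ is large. Lemma 4 gives a constant $c\ge1$ such that, for $y\ge2$,
$$\sum_{m:\ p\mid m\Rightarrow p\le y}\frac{a_f(m)\log m}{m}\le P_f(y)\sum_{p\le y}\log p\sum_k\frac{k\,a_f(p^k)}{p^k}\le cP_f(y)\log y .$$
Take $y=T^{1/(2c)}$. Then the terms $m>T$ contribute at most half of $P_f(y)$. So, uniformly in $f$,
$$P_f(T)\ll P_f(y)\le2\sum_{m\le T}\frac{a_f(m)}m .$$

Let $\bar a(m)$ be the mean of $a_{f+w}(m)$ over $w \bmod m$. This function is multiplicative. The mean number of roots of $f+w$ modulo $p^k$ is $1$, so Lemma 4 gives $\sum_k\bar a(p^k)p^{-k}=1+1/p+O(p^{-2})$. The sum in the lemma is thus $\ll W\sum_{m\le T}\bar a(m)/m\ll W\log T$. $\square$

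## 3. Hessenberg matrices

The *type* of an integer matrix is its list $\mathbf f=(f_1,\dots,f_r)$ of nonconstant monic invariant factors over $\mathbb Q$, ordered so that $f_{k+1}\mid f_k$. These lie in $\mathbb Z[x]$, and their product is the characteristic polynomial. Each characteristic polynomial allows $O(1)$ types.

Fix a type. Partition $\{1,\dots,n\}$ into consecutive intervals $[b_k,e_k]$ containing $d_k=\deg f_k$ elements. Put
$$J=\{1,\dots,n\}\setminus\{e_1,\dots,e_r\},\qquad \delta=\sum_{i\in J}(n-i).$$
Then $\delta=\nu$ if $r=1$, and $\delta\le\nu-1$ otherwise.

Call a real $n\times n$ matrix $H$ *admissible* if:

1. $H_{ij}=0$ for $i>j+1$;
2. the subdiagonal entry $h_i=H_{i+1,i}$ is positive for $i\in J$ and zero otherwise;
3. the diagonal block on $[b_k,e_k]$ has characteristic polynomial $f_k$, for each $k$;
4. the principal submatrix on $[b_k,n]$ is annihilated by $f_k$, for each $k$.

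Conjugation by an upper triangular matrix with positive diagonal preserves admissibility.

The entries $H_{i+1,j}$ with $i\in J$ and $j>i$ are called *free*. They form a vector $\pi(H)\in\mathbb R^\delta$. Write $h=(h_i)_{i\in J}$ and
$$m(h)=\prod_{i\in J}h_i^{\,n-i}.$$

**Lemma 6.** *An admissible matrix $H$ is determined by $h$ and $\pi(H)$.*

*Proof.* Only the rows $b_k$ are missing. We recover them for $k=r,\dots,1$ in turn. Write $b=b_k$ and $e=e_k$. Let $B$ be the principal submatrix on $[b,n]$, and let $\mathbf u$ be the coordinate row vector with index $e$.

For $0\le l<d_k$, the vector $\mathbf uB^l$ is supported on indices at least $e-l$, and its entry at $e-l$ is $h_{e-1}\cdots h_{e-l}$. It does not depend on row $b$ of $B$. Hence
$$0=\mathbf u f_k(B)=h_b\cdots h_{e-1}\cdot(\text{row }b\text{ of }B)+(\text{terms depending only on later rows}).$$
This determines row $b$. $\square$

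Let $U$ be the group of upper unitriangular matrices. Let $U'$ be the subgroup whose rows $i\notin J$ agree with those of the identity.

Let $H$ be admissible, $z\in U(\mathbb R)$ and $H'=z^{-1}Hz$. Then $H'$ has the same subdiagonal as $H$. Row $i+1$ of the identity $zH'=Hz$ reads
$$H'_{i+1,\bullet}+\sum_{l>i+1}z_{i+1,l}H'_{l,\bullet}=h_iz_{i,\bullet}+\sum_{l>i}H_{i+1,l}z_{l,\bullet}.$$
By descending induction on $i$,
$$H'_{i+1,j}=h_iz_{ij}+Q_{ij}\qquad(j>i),\tag{4}$$
where $Q_{ij}$ is an integer polynomial in the entries of $H$ and of the rows of $z$ below row $i$.

Call an integral admissible matrix *reduced* if every free entry satisfies $0\le H_{i+1,j}<h_i$. By (4), working upwards through the rows, exactly one $z\in U'(\mathbb Z)$ carries a given integral admissible matrix to a reduced one. Let $\rho(h)$ be the number of reduced matrices with subdiagonal $h$.

**Lemma 7.** *For $X\geq 2$, summing over integer vectors $h$,*
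$$\sum_{h\in[1,X]^J}\frac{\rho(h)}{m(h)}\le\prod_{k=1}^rP_{f_k}(X).$$

*Proof.* First suppose that $r=1$, and write $f=f_1$. Let $q=(q_1,\dots,q_n)^{\mathsf T}$ be the first column of $\operatorname{adj}(xI-H)$. Computing cofactors gives
$$q_i=h_1\cdots h_{i-1}\det(xI-H_{>i}),$$
where $H_{>i}$ is the principal submatrix on $[i+1,n]$. Also $xq\equiv Hq\pmod f$. Hence the $q_i$ form a $\mathbb Z$-basis of an ideal of $\mathbb Z[x]/(f)$. Its index is the product of their leading coefficients, which is $m(h)$.

Suppose that two reduced matrices $H,H'$ give the same ideal. Both $q_i$ and $q_i'$ have degree $n-i$ and positive leading coefficient, so $q=zq'$ with $z\in U(\mathbb Z)=U'(\mathbb Z)$. Then $H'=z^{-1}Hz$, and therefore $H'=H$. All prime factors of $m(h)$ are at most $X$, so the case $r=1$ follows, for matrices of any size.

In general, Lemma 6 shows that a reduced matrix is determined by its diagonal blocks and the free entries outside them. The $k$-th block is reduced of type $(f_k)$. The free entries outside the blocks have at most $\prod_k\prod_{b_k\le i<e_k}h_i^{n-e_k}$ values. Dividing by $m(h)$ leaves the weight $\prod_k\prod_{b_k\le i<e_k}h_i^{-(e_k-i)}$. Now apply the case $r=1$ to each block. $\square$

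For $X>0$ and $\eta\in(0,\infty)^J$, let $V_X(\eta)$ be the volume in $\mathbb R^\delta$ of
$$\{\pi(H): H\text{ admissible with subdiagonal }\eta,\ |H|\le X\}.$$

**Lemma 8.** *We have $\displaystyle\int V_X(\eta)\prod_{i\in J}\frac{d\eta_i}{\eta_i}\ll X^\delta$.*

*Proof.* The case $J=\emptyset$ is trivial. The integrand vanishes unless every $\eta_i\le X$.

Fix $i\in J$, say $b_k\le i<e_k$. For $H$ as in the definition of $V_X(\eta)$, let $B_1,B_2$ be the principal submatrices on $[b_k,i]$ and $[i+1,e_k]$. By linearity of the determinant in the entry $\eta_i$,
$$f_k(\lambda)=\chi_{B_1}(\lambda)\chi_{B_2}(\lambda)+O(\eta_iX^{d_k-1})\qquad(|\lambda|\le nX).$$
So each eigenvalue of $B_2$ lies within $O(X(\eta_i/X)^{1/n})$ of a root of $f_k$. Thus $\operatorname{tr}B_2$ lies in one of $O(1)$ intervals of that length, which do not depend on $H$.

This trace is a nonempty sum of free entries, so $V_X(\eta)\ll X^\delta(\eta_i/X)^{1/n}$. Taking the geometric mean over $i\in J$ gives
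$$V_X(\eta)\ll X^\delta\prod_{i\in J}(\eta_i/X)^{1/n^2}.$$
Integrating over $(0,X]^J$ proves the lemma. $\square$

## 4. Proof of Theorem 1

Let $N_{\mathbf f}(T)$ count the integer matrices of type $\mathbf f$ with $|A|\le T$.

**Proposition 9.** *Uniformly in $\mathbf f$,*
$$N_{\mathbf f}(T)\ll T^\delta(\log T)^{r-2}\prod_{k=1}^rP_{f_k}(T).$$

By (3), this bound is $O(T^\nu(\log T)^{n-1})$ when $r=1$. When $r\ge2$ it is $O(T^{\nu-1}(\log T)^{2n-2})$. So Proposition 9 implies Theorem 1.

Write each $g\in\mathrm{GL}_n(\mathbb R)$ uniquely as $g=\kappa tz^{-1}$, where $\kappa\in O(n)$, $z\in U(\mathbb R)$ and $t=t(g)=\operatorname{diag}(t_1,\dots,t_n)$ is positive. Here $t_i$ is the distance from the $i$-th column of $g$ to the span of the earlier columns. Put
$$y_i(t)=\prod_{j>i}\frac{t_i}{t_j},\qquad w(t)=\prod_{k=1}^ry_{b_k}(t)^{-1}.$$
Haar measure is
$$dg=\prod_{i=1}^n y_i(t)\,d\kappa\,d^\times t\,dz,$$
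where $d^\times t=\prod dt_i/t_i$ and $dz$ is Lebesgue measure.

Let $\Gamma=\mathrm{GL}_n(\mathbb Z)$. Fix a compact neighbourhood $\Omega$ of the identity such that the sets $\Omega\gamma$, $\gamma\in\Gamma$, are disjoint, and $g^{\pm1}$ has operator norm at most $2$ for $g\in\Omega$. For a sufficiently large $c=c(n)$, put
$$\mathcal T=\{t:\ T^{-c}\le t_i\le T^c\text{ for all }i,\quad 2^{-n}\le t_1\cdots t_n\le2^n\}.$$

**Lemma 10.** *Let $A$ be an integer matrix of type $\mathbf f$ with $|A|\le T$, and let $g\in\Omega$. Then*
$$\sum_\gamma w(t(g\gamma))\gg\log T,$$
*where the sum is over the $\gamma\in\Gamma/U(\mathbb Z)$ with $\gamma^{-1}A\gamma$ admissible and $t(g\gamma)\in\mathcal T$.*

*Proof.* Since $t_i(g\gamma)/t_i(\gamma)\in[1/2,2]$, it suffices to treat $g=I$ and then enlarge $c$. We construct the columns of $\gamma$ one block at a time.

At stage $k$, write $b=b_k$ and $e=e_k$. Assume inductively that:

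- the first $b-1$ columns form a basis of a primitive $A$-stable sublattice $L\subset\mathbb Z^n$;
- $T^{-O(1)}\le t_i\le T^{O(1)}$ for $i<b$;
- the operator $\bar A$ induced on $\Lambda=\mathbb Z^n/L$ has type $(f_k,\dots,f_r)$.

Identify $\Lambda$ with the orthogonal projection of $\mathbb Z^n$ to $L^\perp$. It has rank $s=n-b+1$ and covolume $(t_1\cdots t_{b-1})^{-1}$, and $\bar A$ has operator norm at most $nT$. Since $\Lambda$ is generated by vectors of length at most $1$, it has a basis of vectors of length $O(1)$. The inverse of the basis matrix then has norm at most $T^{O(1)}$.

Call $v\in\Lambda$ *suitable* if it is primitive and its annihilator in $\mathbb Q[x]$ is $(f_k)$. The second condition excludes at most $n$ proper subspaces, namely the kernels of $(f_k/q)(\bar A)$ for irreducible $q\mid f_k$.

Suppose that $s\ge2$. By Möbius inversion, an ellipsoid centred at $0$ and contained in the ball of radius $R'\ge2$ contains $\mathrm{vol}/\zeta(s)+O(R'^{\,s-1}\log R')$ primitive points of $\mathbb Z^s$. A proper subspace contains $O(R'^{\,s-1})$ of them. Apply this in the basis above. There is $c_k=O(1)$ such that, for $R\ge T^{c_k}$, the shell $R<\|v\|\le2R$ contains $\gg R^s/\operatorname{covol}\Lambda$ suitable vectors. Summing over dyadic shells gives
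$$\sum_{\substack{v\text{ suitable}\\ \|v\|\le T^{c_k+1}}}\frac{\operatorname{covol}\Lambda}{\|v\|^s}\gg\log T.\tag{5}$$
If $s=1$, take $c_k=0$. The sum then equals $2$.

Choose any $v$ in this sum. Choose $v_b=v,v_{b+1},\dots,v_e$ so that $v_b,\dots,v_{b+l}$ is a basis of $\Lambda\cap\operatorname{span}(v,\bar Av,\dots,\bar A^lv)$ for each $l<d_k$. Fix the signs so that
$$\bar Av_i\in h_iv_{i+1}+\operatorname{span}(v_b,\dots,v_i),\qquad h_i\in\mathbb Z_{\ge1}\quad(b\le i<e).$$
Lift these vectors to $\mathbb Z^n$ to obtain columns $b,\dots,e$ of $\gamma$.

We have $t_b=\|v\|$ and $h_it_{i+1}\le nTt_i$, so the new $t_i$ are at most $T^{O(1)}$. Also $t_1\cdots t_i\ge1$, as this is the covolume of a sublattice of $\mathbb Z^n$. So the new $t_i$ are at least $T^{-O(1)}$.

The annihilator of $v$ is that of the whole $\mathbb Q[x]$-module $\Lambda\otimes\mathbb Q$. Hence $v$ generates a direct summand, and the quotient has type $(f_{k+1},\dots,f_r)$. This completes the inductive step.

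At the end, $\gamma\in\Gamma$ and $\gamma^{-1}A\gamma$ is admissible. Different sequences of vectors $v$ give different cosets $\gamma U(\mathbb Z)$. Since $t_1\cdots t_n=1$, the summand in (5) equals $y_{b_k}(t)^{-1}$, whatever the later choices are. Sum over the stages from last to first. Every stage contributes a factor $\gg1$, and the first, where $s=n\ge2$, contributes $\gg\log T$. $\square$

*Proof of Proposition 9.* Define
$$F(g)=w(t(g))\,\mathbf 1_{\mathcal T}(t(g))\,\#\{H\text{ integral admissible}:|gHg^{-1}|\le4nT\}.$$
This function is right $U(\mathbb Z)$-invariant. Taking $H=\gamma^{-1}A\gamma$ in Lemma 10 gives
$$N_{\mathbf f}(T)\log T\ll\sum_{\gamma\in\Gamma/U(\mathbb Z)}F(g\gamma)\qquad(g\in\Omega).$$
Integrate over $\Omega$. Since its $\Gamma$-translates are disjoint, the integral of the right side is at most the integral of $F$ over $\mathrm{GL}_n(\mathbb R)/U(\mathbb Z)$.

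The cube $\mathcal C=\{z\in U(\mathbb R):0\le z_{ij}<1\text{ for }i<j\}$ is a fundamental domain for $U(\mathbb Z)\backslash U(\mathbb R)$. With $X=4n^2T$, we obtain
$$N_{\mathbf f}(T)\log T\ll\int_{\mathcal T}w(t)\prod_{i=1}^ny_i(t)\sum_H\operatorname{vol}\{z\in\mathcal C:|tz^{-1}Hzt^{-1}|\le X\}\,d^\times t,\tag{6}$$
where $H$ runs over integral admissible matrices.

Write $H=\gamma^{-1}H_0\gamma$, with $H_0$ reduced and $\gamma\in U'(\mathbb Z)$, and substitute $z\mapsto\gamma z$. The sets $\gamma\mathcal C$ are disjoint and lie in
$$\mathcal C'=\{z\in U(\mathbb R):0\le z_{ij}<1\text{ for }i\notin J,\ j>i\}.$$
So the whole orbit of $H_0$ contributes to the inner sum at most
$$\operatorname{vol}\{z\in\mathcal C':|tz^{-1}H_0zt^{-1}|\le X\}.\tag{7}$$

Let $h$ be the subdiagonal of $H_0$. The matrix $tz^{-1}H_0zt^{-1}$ is admissible, with subdiagonal $\eta_i=h_it_{i+1}/t_i$. By (4), its free entries are $(t_{i+1}/t_j)(h_iz_{ij}+Q_{ij})$.

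Fix the rows $i\notin J$ of $z$, which range over a set of volume $1$. The map from the remaining entries of $z$ to these free entries is a triangular bijection of $\mathbb R^\delta$. Its Jacobian is
$$\prod_{i\in J}\prod_{j>i}\frac{h_it_{i+1}}{t_j}=m(h)\prod_{i\in J}y_{i+1}(t)=m(h)\,w(t)\prod_{i=1}^ny_i(t).$$
The last equality holds because $\{i+1:i\in J\}$ is the complement of $\{b_1,\dots,b_r\}$.

The volume (7) is at most $V_X(\eta)$ divided by this Jacobian. The weights in (6) therefore cancel, leaving
$$N_{\mathbf f}(T)\log T\ll\sum_h\frac{\rho(h)}{m(h)}\int_{\mathcal T}V_X(\eta)\,d^\times t .$$
Only vectors $h$ with all $h_i\le XT^{2c}$ contribute.

In the integral, use the coordinates
$$\log\eta_i\ \ (i\in J),\qquad \log t_{b_k}\ \ (2\le k\le r),\qquad \log(t_1\cdots t_n).$$
They arise from the $\log t_i$ by an invertible affine map with Jacobian $\asymp1$. The $r-1$ middle coordinates range over intervals of length $O(\log T)$, and the last is bounded. By Lemma 8, the integral is $\ll T^\delta(\log T)^{r-1}$. Lemma 7 and (3) finish the proof. $\square$

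## 5. Polynomials with primitive Galois group

For $Y\ge2$, let $\mathcal P(Y)$ be the set of integer polynomials $f=x^n+a_1x^{n-1}+\dots+a_n$ whose complex roots have modulus at most $Y$. Their coefficients satisfy $a_i\ll Y^i$. Call $f$ *exceptional* if it is irreducible and its Galois group is primitive but not $S_n$. The *house* of an algebraic integer is the largest modulus of a conjugate.

**Proposition 11.** *For $n\ge3$, the set $\mathcal P(Y)$ contains $O(Y^{\nu+1/2+\varepsilon})$ exceptional polynomials.*

For $n=3$, an exceptional polynomial has discriminant $y^2\ne0$ with $y\in\mathbb Z$. The classical identity
$$(2a_1^3-9a_1a_2+27a_3)^2+27y^2=4(a_1^2-3a_2)^3$$
and the divisor bound in $\mathbb Q(\sqrt{-3})$ leave $O(Y^\varepsilon)$ values of $a_3$ for each $(a_1,a_2)$. The total is $O(Y^{3+\varepsilon})$. For the rest of this section, assume $n\ge4$.

### 5.1. Varying the constant term

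Write $f=F+a_n$ with $F(0)=0$. There are $O(Y^\nu)$ possible $F$. Let $\xi_1,\dots,\xi_{n-1}$ be the roots of $F'$, and put
$$\Delta_F(u)=\operatorname{disc}(F+u)=\pm n^n\prod_i(u+F(\xi_i)),\qquad \mathrm{DD}(F)=\operatorname{disc}_u\Delta_F .$$

The polynomial $\mathrm{DD}$ is weighted homogeneous, where $a_i$ has weight $i$, and it does not vanish at $x^n+x$. So its leading coefficient in $a_{n-1}$ is a nonzero constant. Hence:

$(*)$ Given $a_1,\dots,a_{n-2}$, only $O(1)$ values of $a_{n-1}$ satisfy $\mathrm{DD}(F)=0$.

Call $F$ *good* if $\Delta_F$ has a simple root.

**Lemma 12.** *Only $O(Y^\nu)$ polynomials $f\in\mathcal P(Y)$ have $F$ not good.*

*Proof.* The point $(\xi_i)\in\mathbb C^{n-1}$ determines $F$, and the values $F(\xi_i)$ are forms of degree $n$ in the $\xi_i$. If they all vanish, then $F'\mid F$, so $F=x^n$ and all $\xi_i=0$. Hence the fibres of the map $(\xi_i)\mapsto(F(\xi_i))$ have no points at infinity, and so are finite.

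If $F$ is not good, it has at most $(n-1)/2$ distinct critical values. Such $F$ therefore lie on a fixed variety of dimension at most $\lfloor(n-1)/2\rfloor\le n-3$. In particular, $(a_1,\dots,a_{n-2})$ is a zero of a fixed nonzero polynomial, and so has $O(Y^{\nu-(n-1)-1})$ possible values. By $(*)$, $a_{n-1}$ then has $O(1)$ values. Finally, $a_n$ has $O(Y^n)$ values. $\square$

We use the following theorem of Browning and Heath-Brown [BH, Theorem 1], in the form given in [CD, Theorem 2.2]. Let $\Phi\in\mathbb Z[y,s]$ be irreducible over $\mathbb Q$, and let $B_1,B_2\ge2$. Let $W$ be the maximum of $B_1^iB_2^j$ over the monomials $y^is^j$ of $\Phi$. Then the number of integer zeros with $|y|\le B_1$ and $|s|\le B_2$ is
$$\ll_{\deg\Phi,\varepsilon}W^\varepsilon\exp\Big(\frac{\log B_1\log B_2}{\log W}\Big).\tag{8}$$

**Lemma 13.** *Fix a good $F$ and a residue class modulo $q\ge1$. The class contains $O(Y^\varepsilon(1+Y^n/q)^{1/2})$ integers $a_n$ for which $F+a_n$ is exceptional and lies in $\mathcal P(Y)$.*

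*Proof.* We may assume that one such $a_n$ exists. The Galois group of $F+u$ over $\mathbb Q(u)$ contains the group of this specialisation, so it is primitive. It also contains a transposition, namely the monodromy around a simple root of $\Delta_F$. By Jordan's theorem it is $S_n$.

Let $\alpha_1,\dots,\alpha_n$ be the roots of $F+u$, and fix a proper subgroup $\Sigma<S_n$. For each coset $\sigma\Sigma$, put
$$\theta_{\sigma\Sigma}=\prod_{\tau\in\sigma\Sigma}\Big(c_0+\sum_ic_i\alpha_{\tau(i)}\Big).$$
By unique factorisation, these are distinct polynomials in $c_0,\dots,c_n$. So we can choose integers $c_i=O(1)$ at which their values are distinct. Then
$$\Phi(y,u)=\prod_{\sigma\Sigma}(y-\theta_{\sigma\Sigma})\in\mathbb Z[y,u]$$
is irreducible, has bounded degree, and is monic of degree at least $2$ in $y$.

Suppose that $F+a_n\in\mathcal P(Y)$ has Galois group $\Sigma$ for some numbering of its roots. Then $\Phi(y,a_n)$ has an integer root of size at most $B_1=Y^{O(1)}$. Substitute $u=u_0+qs$ with $0\le u_0<q$. Apply (8) with $B_2\asymp1+Y^n/q$, noting that $B_1^2\le W\le Y^{O(1)}$. Summing over $\Sigma$ proves the lemma. $\square$

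### 5.2. Ramification

The facts in this subsection follow [B]. Let $f$ be exceptional and $K=\mathbb Q[x]/(f)$. For $p>n$, put $k_p=v_p(\operatorname{disc}K)$, and define
$$C_j=\prod_{p>n,\ k_p\ge j}p\qquad(1\le j\le n-1).$$

Ramification at $p>n$ is tame, so a generator of inertia has $n-k_p$ cycles. The Galois group contains no transposition, so $k_p\ne1$. The primes $p\le n$ contribute a bounded factor to the discriminant. Thus
$$C:=C_1=C_2,\qquad C_1C_2\cdots C_{n-1}\asymp|\operatorname{disc}K|.\tag{9}$$

For $p>n$, the residue degrees above $p$ sum to $n-k_p$. So $f\bmod p$ has at most $n-k_p$ distinct roots in $\overline{\mathbb F}_p$. If $p\mid C$, then $\gcd(f,f')$ modulo $p$ has degree at least $2$. Hence $a_n$ is a multiple root of $\Delta_F$ modulo $p$, and
$$C\mid \mathrm{DD}(F).\tag{10}$$

**Lemma 14.** *Let $1\le j\le n-1$. For exceptional $f\in\mathcal P(Y)$ with given $C_j$ and $a_1,\dots,a_{n-j}$, the coefficient $a_{n+1-j}$ lies in $O(Y^\varepsilon)$ classes modulo $C_j$.*

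*Proof.* For $p\mid C_j$, write $f\equiv\prod_{i=1}^{n-j}(x-r_i)^{m_i}$ over $\overline{\mathbb F}_p$. Here the $m_i$ are positive with sum $n$, and the $r_i$ need not be distinct. The given coefficients determine $\sum_im_ir_i^l$ for $1\le l\le n-j$.

No nonempty subsum of the $m_i$ vanishes modulo $p$. By the Vandermonde determinant, the corresponding homogeneous system has only the zero solution. Bézout's theorem therefore leaves $O(1)$ choices for $f\bmod p$. Multiply over $p\mid C_j$, using $C_j\le|\operatorname{disc}f|\le Y^{O(1)}$. $\square$

### 5.3. Fields of large discriminant

**Lemma 15.** *For fixed $c>0$, there are $O_c(Y^{\nu+1/2+\varepsilon})$ exceptional $f\in\mathcal P(Y)$ with $|\operatorname{disc}K|\ge cY^{2n-2}$.*

*Proof.* By Lemma 12, we may assume that $F$ is good.

*Case 1: $\mathrm{DD}(F)=0$.* By $(*)$, there are $O(Y^{\nu-n+1})$ choices of $F$. Lemma 13 with $q=1$ gives a total of $O(Y^{\nu+1-n/2+\varepsilon})$.

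*Case 2: $\mathrm{DD}(F)\ne0$ and $C>Y^{n-1}$.* For each of the $O(Y^\nu)$ choices of $F$, (10) leaves $O(Y^\varepsilon)$ values of $C$. Lemmas 14 and 13 then leave $O(Y^{1/2+\varepsilon})$ values of $a_n$.

*Case 3: $C\le Y^{n-1}$.* Given $C$, its divisors $C_j$ can be chosen in $O(Y^\varepsilon)$ ways. Put $C_j^*=\min(C_j,Y^{n+1-j})$. This sequence is nonincreasing, and $C_1^*=C$. We claim that
$$C_1^*\cdots C_{n-1}^*\gg_c Y^{2n-2}.\tag{11}$$
If $C_j^*=C_j$ for all $j$, this follows from (9). Otherwise $C_j^*=Y^{n+1-j}$ for some $2\le j\le n-1$. The first $j$ factors then have product at least $Y^{j(n+1-j)}\ge Y^{2n-2}$.

Choose $a_1,\dots,a_n$ in order, using Lemma 14 for $a_2,\dots,a_n$ and also Lemma 13 for $a_n$. By (11), the number of choices is
$$\ll\frac{Y^{\nu+\varepsilon}}{C_2^*\cdots C_{n-1}^*}\Big(\frac{Y^n}{C}\Big)^{1/2}\ll_c Y^{\nu+2-3n/2+\varepsilon}C^{1/2}.$$
Summing over $C\le Y^{n-1}$ gives $O_c(Y^{\nu+1/2+\varepsilon})$. $\square$

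### 5.4. Proof of Proposition 11

Let $K$ arise from an exceptional $f\in\mathcal P(Y)$. Choose $\alpha\in\mathcal O_K\setminus\mathbb Z$ of least house $\lambda$, so that $1\le\lambda\le Y$. By primitivity, $K=\mathbb Q(\alpha)$. All successive minima of $\mathcal O_K$ after the first are $\gg\lambda$. Minkowski's second theorem therefore gives $|\operatorname{disc}K|\gg\lambda^{2n-2}$.

Suppose that $L/2<\lambda\le L$, where $L\geq1$ is a power of $2$. The elements $\alpha+j$ with $0\le j\le L$ have distinct exceptional minimal polynomials in $\mathcal P(2L)$. By Lemma 15, there are $O(L^{\nu-1/2+\varepsilon})$ such fields up to isomorphism.

Two distinct elements of $\mathcal O_K$ with the same trace differ by an element of house at least $\lambda$. By packing in each of $O(Y)$ trace hyperplanes, $\mathcal O_K$ has $O(Y(Y/L)^{n-1})$ elements of house at most $Y$.

Since $\nu\ge n$, the number of exceptional polynomials in $\mathcal P(Y)$ is
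$$\ll Y^n\sum_{L\le2Y}L^{\nu-n+1/2+\varepsilon}\ll Y^{\nu+1/2+\varepsilon},$$
where $L$ runs over powers of $2$. $\square$

## 6. Proof of Theorem 2

For $n=2$ we have $M_2=E_2$, so let $n\ge3$. If $|A|\le T$, then $f=\chi_A\in\mathcal P(nT)$. Suppose that $f$ has no integer root and does not have Galois group $S_n$. By Theorem 1, each such $f$ accounts for $O(T^{\nu+\varepsilon})$ matrices. Since $2\nu=n^2-n$, any family of $O(T^{\nu+1/2+\varepsilon})$ polynomials makes an acceptable contribution.

**Reducible polynomials.** Here $f$ has factors of degrees $k$ and $n-k$ with $2\le k\le n-2$. Since $k(n-k)\ge n$, there are $O(T^{\nu+n-k(n-k)})=O(T^\nu)$ such polynomials.

**Primitive groups.** These are covered by Proposition 11.

**Transitive imprimitive groups.** Let $\alpha$ be a root of $f$. Choose a minimal subfield $K_0\neq\mathbb Q$ of $\mathbb Q(\alpha)$, of degree $d$. Then $n=dm$ with $d,m\ge2$. The polynomial $f$ is the norm of the minimal polynomial
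$$x^m+\omega_1x^{m-1}+\dots+\omega_m\in\mathcal O_{K_0}[x]$$
of $\alpha$ over $K_0$, and $\omega_i$ has house $O(T^i)$.

Let $j$ be least with $\omega_j\notin\mathbb Q$. By minimality, $K_0=\mathbb Q(\omega_j)$. Counting minimal polynomials gives $O(T^{jd(d+1)/2})$ choices for $\omega_j$. Nonzero algebraic integers have house at least $1$, so by packing each other $\omega_i$ has $O(T^{di})$ choices. The total exponent of $T$ is at most
$$\frac{dm(m+1)}2+\frac{jd(d-1)}2\le\frac{n(m+d)}2 .$$
For $n\ge6$ this is at most $\nu$, because $m+d\le n/2+2\le n-1$.

It remains to treat $n=4$, where $d=m=2$ and $\nu=6$.

If $j=1$, the discriminant $D$ of $K_0$ satisfies $|D|\le|\omega_1-\omega_1'|^2\ll T^2$, where the prime denotes conjugation. There are $O(T^2|D|^{-1/2})$ choices for $\omega_1$ and $O(T^4|D|^{-1/2})$ for $\omega_2$. Summing over $D$ gives $O(T^6\log T)$ polynomials, which is acceptable.

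If $j=2$, then
$$f=(x^2+bx)^2+u(x^2+bx)+w$$
with integers $b\ll T$, $u\ll T^2$ and $w\ll T^4$. As $f$ is irreducible, Proposition 9 gives $N_f(T)\ll T^6P_f(T)/\log T$. By Lemma 5, the sum of this bound over $w$ is $O(T^{10})$. Summing over $b$ and $u$ gives $O(T^{13})$.

This proves the bound for $M_n-E_n$. The last assertion of the theorem follows from (1). $\square$

## 7. Proof of Theorem 3

We run the sieve of [OS], with Theorem 1 in place of the uniform bound for determinants. Put $\mathcal D(A)=\operatorname{disc}\chi_A$.

**Local densities.** The group $\mathrm{SL}_n(\mathbb C)$ is connected and has no nontrivial characters. So every irreducible factor of $\mathcal D$ is conjugation invariant, and is therefore a polynomial in the coefficients of $\chi_A$. The discriminant of the generic monic polynomial is irreducible, so $\mathcal D$ is irreducible over $\mathbb C$.

Consequently $\mathcal D$ has $O(p^{n^2-1})$ zeros modulo $p$, of which $O(p^{n^2-2})$ are singular. A proportion $1/p$ of the lifts of a nonsingular zero are zeros modulo $p^2$. Thus $\beta(p)\ll p^{-2}$, and $\beta(m)\ll m^{-2+\varepsilon}$ for squarefree $m$.

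The companion matrix of a polynomial that is separable modulo $p$ shows that $\beta(p)<1$. Hence $\prod_p(1-\beta(p))>0$.

**Main term.** Put $M=T^{1/2}$ and
$$s(A)=\sum_{m\le M,\ m^2\mid\mathcal D(A)}\mu(m).$$
Counting in residue classes modulo $m^2\le T$ gives
$$\begin{aligned}\sum_{|A|\le T}s(A)&=\sum_{m\le M}\mu(m)\beta(m)\big((2T)^{n^2}+O(m^2T^{n^2-1})\big)\\&=(2T)^{n^2}\prod_p(1-\beta(p))+O(T^{n^2-1/2+\varepsilon}).\end{aligned}$$

**Tail.** The $O(T^{n^2-1})$ matrices with $\mathcal D(A)=0$ contribute $O(T^{n^2-1/2})$ to this sum. For all other $A$ we have $s(A)\ll T^\varepsilon$. Moreover, $s(A)$ is the indicator that $\mathcal D(A)$ is squarefree, unless $m^2\mid\mathcal D(A)$ for some squarefree $m>M$.

By Bhargava, Shankar and Wang [BSW, Theorem 1.5], the number of $f\in\mathcal P(nT)$ with $m^2\mid\operatorname{disc}f$ for some squarefree $m>M$ is
$$\ll T^{\nu+n+\varepsilon}\big(M^{-1/2}+T^{-1/5}\big).$$
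To obtain this form, split $m$ into its strongly and weakly dividing parts in the sense of [BSW]. One of these exceeds $M^{1/2}$.

By Theorem 1, these polynomials account for $O(T^{2\nu+n-1/5+\varepsilon})=O(T^{n^2-1/5+\varepsilon})$ matrices. This completes the proof. $\square$
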